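\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\usepackage[hidelinks]{hyperref}

\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{0.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\smallskip\noindent\texttt{#1}\ }

\title{\textbf{\textsc{A short proof of the $L^3$-based strong Onsager theorem}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

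\begin{document}
\maketitle

\begin{abstract}
We give an elementary proof of the $L^3$-based strong Onsager theorem of Giri, Kwon and Novack. We construct a single weak solution of the three-dimensional Euler equations which obeys the local energy inequality, loses kinetic energy at a constant rate, and lies in $C^0_t(B^{\beta}_{3,\infty}\cap L^r)$ for all $\beta<1/3$ and $r<\infty$. The solution consists of two travelling waves. Their profile is obtained by iterating one replacement rule for piecewise constant fields on a tetrahedral mesh.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study distributional solutions of the incompressible Euler equations
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t u+\Div(u\otimes u)+\nabla p=0\\
\Div u=0
\end{cases}
\end{equation}
on $\T^3\times[0,T]$, where $\T^3=(\R/2\pi\Z)^3$. If the velocity $u$ is in $L^3_{t,x}$ and the pressure $p$ is in $L^{3/2}_{t,x}$, the identity
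\begin{equation}\label{eq:balance}
\partial_t\Big(\frac12|u|^2\Big)+\Div\Big(\Big(\frac12|u|^2+p\Big)u\Big)=-D[u]
\end{equation}
defines the Duchon--Robert distribution $D[u]$. The \emph{local energy inequality} is the condition $D[u]\ge0$, which forbids the creation of kinetic energy anywhere in space-time. We measure regularity with the Besov norms
\[
\|v\|_{B^s_{r,\infty}}=\|v\|_{L^r}+\sup_{h\neq0}\frac{\|v(\cdot+h)-v\|_{L^r}}{|h|^s}\,,\qquad 0<s<1,\quad 1\le r<\infty\,.
\]
Duchon and Robert \cite{DR} showed that $D[u]=0$ when $u\in C^0_tB^\beta_{3,\infty}$ with $\beta>1/3$. The $L^3$-based strong Onsager theorem of Giri, Kwon and Novack \cite[Theorem~1.1]{GKN} says that this exponent is sharp even under the local energy inequality. For each $\beta\in(0,1/3)$, it provides solutions in $C^0_t(B^\beta_{3,\infty}\cap L^{1/(1-3\beta)})$ which have $D[u]\ge 0$ and dissipate the total kinetic energy. We prove it in the following slightly stronger form.

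\begin{theorem}[\bf Dissipation and local energy inequality]\label{thm:main}
For every $T>0$ there is a weak solution $(u,p)$ of \eqref{eq:euler} on $\T^3\times[0,T]$ with the following properties.
\begin{enumerate}
\item[(i)] $u\in C^0([0,T];B^s_{r,\infty}(\T^3))$ and $p\in C^0([0,T];L^r(\T^3))$ for all $1\le r<\infty$ and $0<s<1/r$.
\item[(ii)] $D[u]$ is a non-negative measure, carried by two moving planes.
\item[(iii)] There is $c>0$ such that $\frac12\|u(t)\|_{L^2}^2=\frac12\|u(0)\|_{L^2}^2-ct$ for all $t\in[0,T]$.
\end{enumerate}
In particular, $u\in C^0\big([0,T];(B^\beta_{3,\infty}\cap L^{\frac1{1-3\beta}})(\T^3)\big)$ for every $\beta\in(0,1/3)$.
\end{theorem}

\noindent The proof uses nothing beyond basic distribution theory, linear algebra and the inverse function theorem. The references below are given for context and credit.

\subsection{Mathematical and physical background}

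Onsager \cite{Ons} predicted that an ideal fluid can lose energy when its H\"older exponent is below $1/3$. Conservation above this threshold was proved by Constantin, E and Titi \cite{CET}, following Eyink \cite{Ey}. The convex integration program of De Lellis and Sz\'ekelyhidi \cite{DLS09,DLS13} led to Isett's non-conservative solutions in $C^{1/3-}$ \cite{Is18}, and then to the solutions with decreasing total energy of Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}. See \cite{Dr} for a recent survey.

The local inequality is a stronger requirement than the decrease of total energy. It is physically natural, since strong $L^3$ inviscid limits of suitable Navier--Stokes solutions inherit it \cite{DR}. Bounded dissipative solutions satisfying it were built in \cite{DLS10}. Isett \cite{Is22} then reached $C^{1/15-}$, and De Lellis and Kwon \cite{DK} reached $C^{1/7-}$. The sharp exponent on the $L^3$ scale was obtained in \cite{GKN} together with its companion \cite{GKN2}, and this is the only earlier proof we know of. It builds on the intermittent schemes of Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} and of Novack and Vicol \cite{NV}. The latter gives non-conservative solutions in $C^0_t(H^{1/2-}\cap L^{\infty-})$, a class which also contains our solution.

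The scheme of \cite{GKN} produces a dissipation measure with a continuous density. Ours is singular, and our solution resembles a shock: the exponents in (i) lie just below those of $BV\cap L^\infty$. Incompressible flows cannot dissipate through true shocks. Solutions in $L^1_tBV_x\cap L^\infty_{t,x}$ conserve energy \cite{DRI}, and bounded solutions whose velocity and pressure have strong one-sided traces do not dissipate on hypersurfaces \cite{Shv,DRIN}. We do not claim that our solution is bounded, and we say nothing about the H\"older version of the strong Onsager conjecture posed in \cite{Is22}.

\subsection{Blueprint for a piecewise constant scheme}

The construction combines three ideas, which we describe together with their sources.

\subsubsection{Errors with small support}
A Nash iteration reduces the amplitude of the error. We let the amplitude grow and reduce the \emph{support} of the error. Our approximate solutions are constant on the cells of a mesh. In a cell which carries an error, we insert an exact solution oscillating $N$ times faster, so that an error survives only in a boundary layer filling a fraction $O(1/N)$ of the cell. Amplitudes increase by a factor independent of $N$. We let $N$ tend slowly to infinity. At mesh size $\lambda^{-1}$, the increment then has height $\lambda^{o(1)}$ on a set of measure $\lambda^{-1+o(1)}$. Its $B^s_{r,\infty}$ norm is thus at most $\lambda^{s-1/r+o(1)}$, and $r=3$ gives Onsager's exponent.

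Cell-by-cell replacement is a standard method for differential inclusions; see M\"uller and \v{S}ver\'ak \cite{MS}. The work closest to ours in method is that of R\"uland, Zillinger and Zwicknagl \cite{RZZ1,RZZ2} in elasticity. They obtain $W^{s,r}$ regularity, for $sr$ below a positive threshold, by balancing $L^1$ decay against $BV$ growth. We reach the whole range $sr<1$ because one oscillation, at one scale, removes all of the error from the bulk of a cell. For fluids, errors were concentrated on shrinking sets of times in \cite{BCV}.

\subsubsection{Travelling waves}
As in \cite{DLS09}, we write the equations as linear conservation laws together with a pointwise constraint. As in \cite{Is22,GK}, the energy flux is one of the unknowns. In the time-dependent problem the energy density is an unknown too, and it limits the size of the oscillations one may add. We therefore iterate on the \emph{stationary} equations, which involve only fluxes. (Bounded stationary solutions were constructed by convex integration in \cite{CS}.) Every triple of mass, momentum and energy fluxes turns out to be the mean flux of a Mikado flow with eighteen fixed pipes. Mikado flows are due to Daneri and Sz\'ekelyhidi \cite{DS}, and their third moments were used to produce energy flux in \cite{DK}.

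Our stationary flow enters a slab as a shear flow and leaves it as a uniform flow. It loses energy on the way, as in the classical Borda--Carnot computation in hydraulics. In a moving frame it is a front which brings a shear flow to rest, and two such fronts fit together on the torus. Starting from a piecewise constant relaxed solution with planar interfaces is in the spirit of the fan subsolutions of \cite{CDK}.

\subsubsection{Cutting off the pipes}
To repeat the construction, we must confine the Mikado flow to a cell while keeping its fluxes divergence-free and piecewise constant. Smooth cutoffs are therefore unavailable, and the momentum flux must also remain symmetric. We use Airy stress functions made from a classical piecewise quadratic spline, the Zwart--Powell element \cite{Zw,BHR}. The resulting scheme needs no mollification, flow maps, material derivative estimates or inverse divergence operators. Pipes of different generations need not avoid each other.

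\subsection{Organization}
Section~\ref{sec:ind} states the inductive proposition and deduces Theorem~\ref{thm:main} from it. Section~\ref{sec:setup} constructs the Mikado flows and their cutoffs. Section~\ref{sec:proof} proves the inductive proposition.

\section{Inductive proposition and proof of the main theorem}\label{sec:ind}

\subsection{Notation and step functions}

The letter $C$ denotes universal constants, and pointwise statements are understood almost everywhere. We work on $\R^3$ and on the cylinder $X=(\R/8\Z)^2\times\R$.

The \emph{mesh planes} are the planes
\[
\{x_i=n\}\,,\qquad \{x_i+x_j=n\}\,,\qquad \{x_i-x_j=n\}\qquad (i\neq j,\ n\in\Z)\,.
\]
They cut each unit lattice cube into $24$ congruent open tetrahedra. Each is spanned by an edge of the cube, the centre of an adjacent face, and the centre of the cube. For a positive integer $\lambda$, a \emph{$\lambda$-cell} is the image of one of these tetrahedra under $x\mapsto x/\lambda$. A function on $\R^3$ or $X$ is \emph{$\lambda$-step} if it is constant on every $\lambda$-cell. Integer dilations map mesh planes to mesh planes, so a $\lambda$-step function is also $\lambda N$-step for every positive integer $N$. Since all cells are similar, every $\lambda$-cell $\Delta$ satisfies
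\begin{equation}\label{eq:layer}
\big|\{x\in\Delta:\dist(x,\partial\Delta)\le d\}\big|\le C\lambda d\,|\Delta|\qquad\text{for all }d>0\,.
\end{equation}

\begin{lemma}[\bf Besov norms of step functions]\label{lem:besov}
Let $H$ be a $\lambda$-step function on $X$ with bounded support. For $1\le r<\infty$ and $0<s<1/r$,
\[
\|H\|_{B^s_{r,\infty}(X)}\le C\lambda^s\,\|H\|_{L^\infty}\,|\{H\neq0\}|^{1/r}\,.
\]
\end{lemma}

\begin{proof}
The bound for $\|H\|_{L^r}$ is clear. Suppose that $H(x+h)\ne H(x)$. Then $x$ and $x+h$ lie in different cells, so each is within $|h|$ of the boundary of its own cell. Moreover $H\ne0$ on at least one of the two cells. By \eqref{eq:layer}, the set of such $x$ has measure at most
\[
C\min(1,\lambda|h|)\,|\{H\ne0\}|\le C(\lambda|h|)^{sr}\,|\{H\neq0\}|\,.
\]
On this set $|H(x+h)-H(x)|\le2\|H\|_{L^\infty}$, and the claim follows.
\end{proof}

\subsection{Relaxed equations}

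A \emph{state} is a triple $Z=(v,S,Q)\in\R^3\times\R^{3\times3}_{\rm sym}\times\R^3$, whose entries represent fluxes of mass, momentum and energy. For a field of states we write $\Div Z=(\Div v,\Div S,\Div Q)$. A velocity $v$ and a pressure $P$ determine the state
\[
F(v,P)=\Big(v,\ v\otimes v+P\,\Id,\ \big(\tfrac12|v|^2+P\big)v\Big)\,,
\]
and we put $K=F(\R^3\times\R)$. Our relaxed equations are the linear system
\begin{equation}\label{eq:relaxed}
\Div Z=(0,0,-\mu)\quad\text{on }X\,,\qquad \mu=\tfrac12\,\delta_0(x_3)\,.
\end{equation}
A solution of \eqref{eq:relaxed} with values in $K$ is the same thing as a stationary Euler flow with dissipation $\mu$. Accordingly, we call $\Omega(Z)=\{x:Z(x)\notin K\}$ the \emph{error set} of $Z$.

For $\kappa>0$ we define the scaling and the size of a state by
\[
\kappa\star(v,S,Q)=(\kappa v,\kappa^2S,\kappa^3Q)\,,\qquad [(v,S,Q)]=\max\big(|v|,|S|^{1/2},|Q|^{1/3}\big)\,.
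\]
The map $Z\mapsto\kappa\star Z$ is linear, preserves $K$ and divergence-free fields, and multiplies $[Z]$ by $\kappa$. We will also use that if $G$ is a symmetric divergence-free tensor field, then $\Div(G\xi)=\xi\cdot\Div G=0$ for every constant vector $\xi$.

\subsection{Inductive proposition and the proof of Theorem~\ref{thm:main}}

Each stage of the iteration is an application of the following statement.

\begin{proposition}[\bf Inductive proposition]\label{prop:main}
There is a universal constant $M\ge1$ with the following property. Let $\lambda,N$ be positive integers, and let $Z$ be a $\lambda$-step field of states on $X$ with bounded error set. Then there is a $\lambda N$-step field of states $Z'$ on $X$ such that
\[
\Div Z'=\Div Z\,,\qquad Z'=Z\ \text{ outside }\Omega(Z)\,,\qquad [Z']\le M[Z]\,,\qquad |\Omega(Z')|\le\frac MN\,|\Omega(Z)|\,.
\]
\end{proposition}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
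We first build a stationary flow on $X$ and then set it in motion.

\step{Step 1: The initial field.}
Let $f(\tau)=(-1)^{\lfloor \tau\rfloor}$, so that $f$ is odd and $f(\tau\pm1)=-f(\tau)$. Define a symmetric $1$-step tensor field on $X$ by
\[
G_0=\begin{cases}
f(x_1)\,e_3\otimes e_3\,, & x_3<0\,,\\[2pt]
\frac12f(x_1)\,e_3\otimes e_3+\frac14\sum_{\pm}f(x_1\mp x_3)\,(e_3\pm e_1)\otimes(e_3\pm e_1)\,, & 0<x_3<1\,,\\[2pt]
0\,, & x_3>1\,.
\end{cases}
\]
Every term has the form $g\,\xi\otimes\xi$ with $\xi\cdot\nabla g=0$, so $G_0$ is divergence-free in each of the three regions. From inside the middle region, the trace of $G_0e_3$ is $f(x_1)e_3$ at $x_3=0$ and zero at $x_3=1$. These values match the traces from outside, so $\Div G_0=0$ on $X$. Set
\[
Z_0=(v_0,S_0,Q_0)=(G_0e_3,\ 2G_0,\ 2G_0e_3)+
\begin{cases}
(e_3,\ 2\,e_3\otimes e_3,\ 2e_3)\,, & x_3<0\,,\\[2pt]
(e_3,\ e_3\otimes e_3+\Id,\ \frac32e_3)\,, & x_3>0\,.
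\end{cases}
\]
The first summand is divergence-free. In the second, the normal fluxes of mass and momentum are continuous across $\{x_3=0\}$, while the normal flux of energy drops from $2$ to $\frac32$. Hence $Z_0$ is a bounded $1$-step solution of \eqref{eq:relaxed}. Since $1+f$ takes only the values $0$ and $2$, we have $(1+f)^2=\frac12(1+f)^3=2(1+f)$. Therefore
\begin{equation}\label{eq:ends}
Z_0=F\big((1+f(x_1))e_3,\,0\big)\quad\text{for }x_3<0\,,\qquad Z_0=F(e_3,1)\quad\text{for }x_3>1\,.
\end{equation}
In particular, $\Omega(Z_0)$ lies in the slab $\{0<x_3<1\}$, which has volume $64$.

\step{Step 2: The stationary solution.}
Put $\lambda_q=q!$ for $q\geq 0$. Given $Z_q$, let $Z_{q+1}$ be the field provided by Proposition~\ref{prop:main} with $\lambda=\lambda_q$ and $N=q+1$. Then $Z_q$ is a $\lambda_q$-step solution of \eqref{eq:relaxed}, the sets $\Omega_q=\Omega(Z_q)$ decrease, and
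\[
[Z_q]\le CM^q\,,\qquad |\Omega_q|\le 64\,M^q\lambda_q^{-1}\,.
\]
The increment $Z_{q+1}-Z_q$ is $\lambda_{q+1}$-step, is bounded by $CM^{3q}$, and vanishes outside $\Omega_q$. For $1\le r<\infty$ and $0<s<1/r$, Lemma~\ref{lem:besov} gives
\[
\|Z_{q+1}-Z_q\|_{B^s_{r,\infty}(X)}\le C\lambda_{q+1}^s\,M^{3q}\big(M^q\lambda_q^{-1}\big)^{1/r}\le C\,(q+1)\,M^{4q}\,(q!)^{s-1/r}\,.
\]
The right side is summable in $q$. Thus $Z_q$ converges to a solution $Z=(v,S,Q)$ of \eqref{eq:relaxed}, and
\begin{equation}\label{eq:reg}
Z-Z_0\in B^s_{r,\infty}(X)\qquad\text{for all }1\le r<\infty,\ 0<s<1/r\,.
\end{equation}
Outside $\Omega_q$ we have $Z=Z_q\in K$. Since $|\Omega_q|\to0$, it follows that $Z=F(v,P)$ almost everywhere, where $P=\frac13(\tr S-|v|^2)$ is in $L^r_{\rm loc}$ for all $r<\infty$. Outside the slab $\{0<x_3<1\}$, the field $Z$ is still given by \eqref{eq:ends}.

\step{Step 3: Two travelling waves.}
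Let $w=v-e_3$, and for $0\le t\le1$ define
\[
(u^-,p^-)(x,t)=(w,P)\big(x+(2+t)e_3\big)\,.
\]
On functions of $x+(2+t)e_3$ we have $\partial_t=\partial_3$. By \eqref{eq:relaxed}, we have $\Div w=0$ and
\begin{align*}
\partial_3w+\Div(w\otimes w)+\nabla P&=\Div S-(\Div v)\,e_3=0\,,\\
\partial_3\big(\tfrac12|w|^2\big)+\Div\big((\tfrac12|w|^2+P)w\big)&=\Div\big(\tfrac12|w|^2v+Pw\big)=\Div\big(Q-Se_3+\tfrac12v\big)=-\mu\,.
\end{align*}
These computations use only pointwise algebra under the divergence. Hence $(u^-,p^-)$ solves the Euler equations on $X$, with $D[u^-]=\frac12\delta_0(x_3+2+t)$. The reflected pair
\[
(u^+,p^+)(x,t)=(-u^-,p^-)(-x,t)
\]
is also a solution, with $D[u^+]=\frac12\delta_0(x_3-2-t)$. By \eqref{eq:ends} and the oddness of $f$, for all $t\in[0,1]$,
\[
(u^\pm,p^\pm)=(f(x_1)e_3,\,0)\quad\text{where }\pm x_3>3\,,\qquad (u^\pm,p^\pm)=(0,1)\quad\text{where }\pm x_3<1\,.
\]

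The two open slabs $\{-5<x_3<1\}$ and $\{-1<x_3<5\}$ cover the torus $(\R/8\Z)^3$. Let $(u,p)$ equal $(u^-,p^-)$ on the first and $(u^+,p^+)$ on the second. The slabs overlap where $|x_3|<1$ and where $|x_3-4|<1$ modulo $8$, and there the two definitions agree. So $(u,p)$ is a weak solution on $(\R/8\Z)^3\times[0,1]$, and
\begin{equation}\label{eq:D}
D[u]=\tfrac12\,\delta_0(x_3+2+t)+\tfrac12\,\delta_0(x_3-2-t)\ge0\,.
\end{equation}

\step{Step 4: Continuity in time and conclusion.}
On the first slab, $u(x,t)=V(x+(2+t)e_3)$, where
\[
V=\one_{\{|x_3|<4\}}\,w=(v-v_0)+\one_{\{|x_3|<4\}}\,(v_0-e_3)\,.
\]
Fix $0<s<s'<1/r$. By \eqref{eq:reg} and Lemma~\ref{lem:besov}, $V\in B^{s'}_{r,\infty}(X)$. Writing $\mathsf d_hV=V(\cdot+h)-V$, we have
\[
\|\mathsf d_h\mathsf d_kV\|_{L^r}\le2\|V\|_{B^{s'}_{r,\infty}}\min(|h|,|k|)^{s'}\le2\|V\|_{B^{s'}_{r,\infty}}|h|^s|k|^{s'-s}\,.
\]
Thus $\|\mathsf d_kV\|_{B^s_{r,\infty}}\to0$ as $k\to0$, and the translates of $V$ vary continuously in $B^s_{r,\infty}$. The same holds for the reflected profile. Using a smooth partition of unity subordinate to the two slabs, we obtain $u\in C^0_tB^s_{r,\infty}$. Similarly $p\in C^0_tL^r$, because translations are continuous in $L^r$.

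In particular the kinetic energy is continuous in time. Testing \eqref{eq:balance} with functions of $t$ and using \eqref{eq:D}, we see that its derivative is $-64$. Finally, we replace $(u,p)$ by $(au,a^2p)(bx,abt)$ with $b=4/\pi$ and $ab=1/T$. This is a solution on $\T^3\times[0,T]$ satisfying (i)--(iii).
\end{proof}

\section{Convex integration set-up}\label{sec:setup}

This section takes place on $\R^3$ at mesh size one. The directions and pipes chosen here are used at every stage of the iteration.

\subsection{Piecewise constant Mikado flows}

We use the six directions
\[
\Xi=\{e_i+\sigma e_j:\ 1\le i<j\le3,\ \sigma=\pm1\}\,.
\]
They span $\R^3$, the matrices $\xi\otimes\xi$ span $\R^{3\times3}_{\rm sym}$, and
\begin{equation}\label{eq:Xi}
|\xi|^2=2\,,\qquad\sum_{\xi\in\Xi}\xi\otimes\xi=4\,\Id\,.
\end{equation}
Given $\xi=e_i+\sigma e_j$, let $k$ be the remaining index and introduce the transverse coordinates
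\begin{equation}\label{eq:yz}
y=\tfrac12(x_i-\sigma x_j)\,,\qquad z=x_k\,.
\end{equation}
For a positive integer $L$, a \emph{pipe} of direction $\xi$ and period $L$ is a level set of the map
\[
x\mapsto(\lfloor y\rfloor,\lfloor z\rfloor)\bmod L\ \in(\Z/L\Z)^2\,.
\]
It is a periodic array of rectangular tubes parallel to $\xi$, with volume fraction $L^{-2}$.

\begin{lemma}[\bf Disjoint pipes]\label{lem:pipes}
For some $L$ there are eighteen pairwise disjoint pipes $\Pi_{\xi,m}$ of period $L$, indexed by $\xi\in\Xi$ and $m\in\{1,2,3\}$, such that $\Pi_{\xi,m}$ has direction $\xi$.
\end{lemma}

\begin{proof}
Two sets $b+\R\xi+\Z^3$ and $b'+\R\xi'+\Z^3$ meet only if $b-b'$ lies in the null set $\R\xi+\R\xi'+\Z^3$. So we can choose points $b_{\xi,m}$ for which the eighteen sets $\Gamma_{\xi,m}=b_{\xi,m}+\R\xi+\Z^3$ are pairwise disjoint. They project to disjoint circles in $\R^3/\Z^3$, so their mutual distances are at least some $d>0$.

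Take $L>6/d$, and let $\Pi_{\xi,m}$ be the pipe of direction $\xi$ containing $Lb_{\xi,m}$. The linear map $(y,z)$ has kernel $\R\xi$ and sends $2e_i$ and $e_k$ to $(1,0)$ and $(0,1)$. Hence every point of $\Pi_{\xi,m}$ belongs to $L\Gamma_{\xi,m}+2\alpha e_i+\alpha'e_k$ for some $|\alpha|,|\alpha'|<1$. It is therefore within distance $3$ of $L\Gamma_{\xi,m}$. Since $Ld>6$, the pipes are disjoint.
\end{proof}

We fix this $L$ and these pipes, and set $\theta=L^{-2}$ and $P_*=-8\theta$. Real amplitudes $a_{\xi,m}$ define the Mikado flow $W=\sum_{\xi,m}a_{\xi,m}\one_{\Pi_{\xi,m}}\xi$. Since the pipes are disjoint and $|\xi|^2=2$,
\begin{equation}\label{eq:mikado}
F(W,P_*)=(0,P_*\Id,0)+\sum_{\xi,m}\one_{\Pi_{\xi,m}}\,Y_\xi(a_{\xi,m})\,,\qquad
Y_\xi(a):=\big(a\,\xi,\ a^2\,\xi\otimes\xi,\ (a^3+P_*a)\,\xi\big)\,.
\end{equation}
The next lemma says that the mean of this field can be any small state.

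\begin{lemma}[\bf Prescribing the mean fluxes]\label{lem:mean}
There is $\varepsilon>0$ such that every state $\bar Z$ with $[\bar Z]\le\varepsilon$ can be written as
\begin{equation}\label{eq:mean}
\bar Z=(0,P_*\Id,0)+\sum_{\xi,m}\theta\,Y_\xi(a_{\xi,m})\qquad\text{with }|a_{\xi,m}|\le2\,.
\end{equation}
\end{lemma}

\begin{proof}
For each $\xi$ put
\[
(\alpha_\xi,\beta_\xi,\gamma_\xi)=\Big(\sum_ma_{\xi,m}\,,\ \sum_ma_{\xi,m}^2-2\,,\ \sum_ma_{\xi,m}^3\Big)\,.
\]
As a function of $(a_{\xi,1},a_{\xi,2},a_{\xi,3})$, this triple vanishes at $(-1,0,1)$, and its Jacobian determinant there is $12$. By the inverse function theorem, it takes every sufficiently small value with $|a_{\xi,m}|\le2$. By \eqref{eq:Xi} we have $P_*\Id=-2\theta\sum_\xi\xi\otimes\xi$, so the right side of \eqref{eq:mean} equals
\[
\theta\sum_{\xi\in\Xi}\big(\alpha_\xi\,\xi,\ \beta_\xi\,\xi\otimes\xi,\ (\gamma_\xi+P_*\alpha_\xi)\,\xi\big)\,.
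\]
This is a linear function of $(\alpha_\xi,\beta_\xi,\gamma_\xi)_{\xi\in\Xi}\in\R^{18}$. It is onto the space of states by the spanning properties of $\Xi$, and so it maps neighbourhoods of zero to neighbourhoods of zero.
\end{proof}

\subsection{Piecewise constant cutoffs}

The difference between \eqref{eq:mikado} and \eqref{eq:mean} is built from the functions $\one_\Pi-\theta$. It will be enough to localize the corresponding stresses.

\begin{lemma}[\bf Cutting off a pipe]\label{lem:cutoff}
Let $\Pi$ be one of the eighteen pipes, let $\xi$ be its direction, and let $U\subset\R^3$ be a bounded open set. There is a symmetric $1$-step tensor field $G$ with $\Div G=0$ on $\R^3$ and $|G|\le C$, such that
\[
G=0\quad\text{outside }U\,,\qquad G=(\one_\Pi-\theta)\,\xi\otimes\xi\quad\text{on }\{x\in U:\dist(x,\partial U)>C\}\,.
\]
The constant $C$ does not depend on $U$.
\end{lemma}

\begin{proof}
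We write $(\one_\Pi-\theta)\,\xi\otimes\xi$ as a sum of compactly supported, symmetric, divergence-free $1$-step fields, and then discard the terms that are not supported in $U$.

\step{Step 1: A spline in the plane.}
For $d\in\{(1,0),(0,1),(1,1),(1,-1)\}$, let $\rho_d$ be the uniform probability measure on the segment from $0$ to $d$ in $\R^2$. Then $d\cdot\nabla\rho_d=\delta_0-\delta_d$. The convolution of two different $\rho_d$ is a multiple of the indicator function of the parallelogram spanned by their directions. Let
\[
\phi=\phi(\zeta_1,\zeta_2)=\rho_{(1,0)}*\rho_{(0,1)}*\rho_{(1,1)}*\rho_{(1,-1)}
\]
be the Zwart--Powell element. It is a bounded function with compact support, and we need two facts about it.

First, for $d\ne d'$ the distribution $(d\cdot\nabla)(d'\cdot\nabla)\phi$ is the convolution of $(\delta_0-\delta_d)*(\delta_0-\delta_{d'})$ with the two remaining measures. It is thus a linear combination of indicators of parallelograms whose sides lie on the lines
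\begin{equation}\label{eq:lines}
\zeta_1\in\Z\,,\qquad\zeta_2\in\Z\,,\qquad\zeta_1+\zeta_2\in\Z\,,\qquad\zeta_1-\zeta_2\in\Z\,.
\end{equation}
The operators $\partial_1\partial_2$, $\partial_1(\partial_1+\partial_2)$ and $\partial_2(\partial_1+\partial_2)$ are of this form and span all second derivatives. Hence every second distributional derivative of $\phi$ is a bounded function, locally constant off the lines \eqref{eq:lines}.

Second, $\rho_{(1,0)}*\rho_{(0,1)}$ is the indicator of the unit square, and its horizontal integer translates add up to $\one_{(0,1)}(\zeta_2)$. Convolving with the other two measures gives
\begin{equation}\label{eq:psi}
\sum_{n\in\Z}\phi(\zeta_1-n,\zeta_2)=\psi(\zeta_2)\,,\qquad\psi=\one_{(0,1)}*\one_{(0,1)}*\one_{(-1,0)}\,,\qquad\psi''=\one_{(-1,0)}-2\,\one_{(0,1)}+\one_{(1,2)}\,.
\end{equation}

\step{Step 2: Compactly supported stresses.}
Let $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ be linear coordinates on $\R^3$. We call them \emph{adapted} if $\zeta(\xi)=(1,0,0)$ and the integer level sets of $\zeta_1$, $\zeta_2$, $\zeta_3$ and $\zeta_1\pm\zeta_2$ are mesh planes. For such coordinates let $\eta$ be the vector with $\zeta(\eta)=(0,1,0)$, so that $\partial_\xi=\xi\cdot\nabla$ and $\partial_\eta=\eta\cdot\nabla$ are the derivatives in $\zeta_1$ and $\zeta_2$. For $n\in\Z^3$ define
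\begin{align*}
\Phi_n&=\phi(\zeta_1-n_1,\zeta_2-n_2)\,\one_{(0,1)}(\zeta_3-n_3)\,,\\
A_n&=\partial_\eta^2\Phi_n\ \xi\otimes\xi-\partial_\xi\partial_\eta\Phi_n\,(\xi\otimes\eta+\eta\otimes\xi)+\partial_\xi^2\Phi_n\ \eta\otimes\eta\,.
\end{align*}
The fields $A_n$ are symmetric, and they are translates of one compactly supported field. No derivative in their definition falls on the indicator function, so by Step~1 they are bounded and $1$-step. In the sense of distributions,
\[
\Div A_n=\big(\partial_\xi\partial_\eta^2\Phi_n-\partial_\eta\partial_\xi\partial_\eta\Phi_n\big)\,\xi+\big(\partial_\eta\partial_\xi^2\Phi_n-\partial_\xi\partial_\xi\partial_\eta\Phi_n\big)\,\eta=0\,.
\]
By \eqref{eq:psi}, the locally finite sum $\sum_{n_1}\Phi_n$ does not depend on $\zeta_1$, and
\begin{equation}\label{eq:sumA}
\sum_{n_1\in\Z}A_n=\psi''(\zeta_2-n_2)\,\one_{(0,1)}(\zeta_3-n_3)\ \xi\otimes\xi\,.
\end{equation}

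In the notation of \eqref{eq:yz}, both coordinate systems
\[
\zeta=\big(\tfrac12(x_i+\sigma x_j),\,y,\,z\big)\qquad\text{and}\qquad\zeta'=(x_i,\,z,\,y)
\]
are adapted. Indeed, the integer level sets of $\frac12(x_i\pm\sigma x_j)$ are mesh planes, while $\zeta_1+\zeta_2=x_i$, $\zeta_1-\zeta_2=\sigma x_j$ and $\zeta_1'\pm\zeta_2'=x_i\pm x_k$. We denote the two resulting families of fields by $A_n$ and $A_n'$.

\step{Step 3: Decomposition and truncation.}
We have $\one_\Pi-\theta=g(\lfloor y\rfloor,\lfloor z\rfloor)$ for a function $g$ on $(\Z/L\Z)^2$ with sum zero. Let $\mathsf D_1$ and $\mathsf D_2$ be the centred second differences in the two variables of $(\Z/L\Z)^2$. The discrete Laplacian $\mathsf D_1+\mathsf D_2$ is symmetric, and its kernel consists of the constants by the maximum principle. So there is a function $c$ on $(\Z/L\Z)^2$ with $\mathsf D_1c+\mathsf D_2c=g$. We fix one such $c$ for each pipe and regard it as a periodic function on $\Z^2$. By \eqref{eq:sumA} and the formula for $\psi''$,
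\[
\sum_{n\in\Z^3}c(n_2,n_3)A_n=(\mathsf D_1c)(\lfloor y\rfloor,\lfloor z\rfloor)\ \xi\otimes\xi\,,\qquad
\sum_{n\in\Z^3}c(n_3,n_2)A_n'=(\mathsf D_2c)(\lfloor y\rfloor,\lfloor z\rfloor)\ \xi\otimes\xi\,.
\]
Adding these identities gives
\[
(\one_\Pi-\theta)\,\xi\otimes\xi=\sum_{n\in\Z^3}c(n_2,n_3)A_n+\sum_{n\in\Z^3}c(n_3,n_2)A_n'\,.
\]
Each term on the right is bounded by $C$ and has support of diameter at most $C$, and each point lies in at most $C$ of the supports. Let $G$ be the sum of those terms whose support is contained in $U$. If $x\in U$ and $\dist(x,\partial U)>C$, then every term whose support contains $x$ is retained. Thus $G$ has all the stated properties.
\end{proof}

\section{Proof of the inductive proposition}\label{sec:proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:main}]
The set $\Omega(Z)$ is a finite union of $\lambda$-cells, and we modify $Z$ on each of them separately. Let $\Delta$ be one of these cells, lifted to $\R^3$, and let $Z_\Delta$ be the value of $Z$ on it. Since $0\in K$, we have $Z_\Delta\ne0$. So we may write
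\[
Z_\Delta=\kappa\star\bar Z\,,\qquad\kappa=[Z_\Delta]/\varepsilon\,,\qquad[\bar Z]=\varepsilon\,.
\]
Choose amplitudes $a_{\xi,m}$ for $\bar Z$ by Lemma~\ref{lem:mean}, and let $W$ be the corresponding Mikado flow. Let $G_{\xi,m}$ be the field given by Lemma~\ref{lem:cutoff} for the pipe $\Pi_{\xi,m}$ and the dilated cell $U=\lambda N\Delta$. Define
\[
H=\sum_{\xi,m}\Big(\tfrac12a_{\xi,m}\,G_{\xi,m}\xi\,,\ \ a_{\xi,m}^2\,G_{\xi,m}\,,\ \ \tfrac12\big(a_{\xi,m}^3+P_*a_{\xi,m}\big)\,G_{\xi,m}\xi\Big)\,.
\]
This is a $1$-step field of states which vanishes outside $U$. It satisfies $\Div H=0$ on $\R^3$ and $[\bar Z+H]\le C$. Since $\frac12(\xi\otimes\xi)\xi=\xi$, at points of $U$ with $\dist(x,\partial U)>C$ we have
\begin{equation}\label{eq:exact}
\bar Z+H=\bar Z+\sum_{\xi,m}(\one_{\Pi_{\xi,m}}-\theta)\,Y_\xi(a_{\xi,m})=F(W,P_*)\in K\,,
\end{equation}
where the second equality follows from \eqref{eq:mean} and \eqref{eq:mikado}.

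Now set $H_\Delta(x)=\kappa\star H(\lambda Nx)$. This field is $\lambda N$-step, is divergence-free, and vanishes outside $\Delta$, so we may regard it as a divergence-free field on $X$. On $\Delta$ it satisfies
\[
[Z_\Delta+H_\Delta]\le C\kappa=C\varepsilon^{-1}[Z_\Delta]\,.
\]
By \eqref{eq:exact}, $Z_\Delta+H_\Delta\in K$ at all points of $\Delta$ farther than $C/(\lambda N)$ from $\partial\Delta$. By \eqref{eq:layer}, the remaining part of $\Delta$ has measure at most $C|\Delta|/N$. None of these constants depends on $\lambda$, $N$, $\Delta$ or $Z$. Therefore
\[
Z'=Z+\sum_{\Delta\subset\Omega(Z)}H_\Delta
\]
has the four required properties, with a universal constant $M$.
\end{proof}

\end{document}
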